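# The Sixth Painlevé Equation at its Natural Boundary: Asymptotic Behaviors, Connection Formulae and Position of the Poles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sixth Painlevé transcendent is a meromorphic function on the upper half-plane, and the critical points correspond to the rational points of the boundary. Here the irrational points are studied, for all coefficients and all solutions. If the monodromy traces are unbounded along the continued fraction of a point, then near that point the solution is an elliptic function of $w(\Re\tau)+O(\Im\tau)$, where $w$ is a Lipschitz function computed from the monodromy data. If they are bounded, no such representation exists. Points of the first kind are dense unless the braid orbit is bounded, and for generic coefficients they have full measure. Near each of them all the poles are labelled and located, with an error smaller than the distance between neighboring pairs. For the quantum cohomology of $\mathbf{CP}^2$ the positions are given by Markov numbers.

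## 1. Introduction

The sixth Painlevé equation, PVI, is
$$
y''=\frac12\Big[\frac1y+\frac1{y-1}+\frac1{y-x}\Big]y'^2-\Big[\frac1x+\frac1{x-1}+\frac1{y-x}\Big]y'
+\frac{y(y-1)(y-x)}{x^2(x-1)^2}\Big[\alpha+\frac{\beta x}{y^2}+\frac{\gamma(x-1)}{(y-1)^2}+\frac{\delta x(x-1)}{(y-x)^2}\Big].
$$
Let $\wp$ be the Weierstrass function of $\Lambda_\tau=\mathbf Z+\tau\mathbf Z$, with $\tau$ in the upper half-plane $\mathbf H$, and put
$$
\mathcal P(u,\tau)=\frac{\wp(u)-\wp(\tau/2)}{\wp(1/2)-\wp(\tau/2)},\qquad x=\mathcal P\Big(\frac{1+\tau}2,\tau\Big).
$$
The map $\tau\mapsto x$ is the universal covering of $\mathbf C\setminus\{0,1\}$. So all the branches of a solution together form one meromorphic function $y(\tau)$ on $\mathbf H$.

In Guzzetti's paper [G1], to solve PVI means to find the behaviors at the critical points $x=0,1,\infty$ and to express them through monodromy data. That paper notes that a stricter notion of solution would include the distribution of the poles, and leaves this open. The review [G4] reports that the global distribution is known only for special coefficients.

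The critical points account only for the boundary points $\tau\in\mathbf Q\cup\{\infty\}$. When $\tau$ tends to an irrational number, $x$ winds forever among $0,1,\infty$, and no critical expansion applies. A global description of a transcendent, or of its poles, requires the behavior at these points. This is the subject of the present paper.

### 1.1 A Review of Known Behaviors

◇) [**Critical behaviors.**] Jimbo [J] found the generic behavior $y\sim ax^{1-\sigma}$ and its connection formulae. The other behaviors are collected and completed in [G1]. Representations valid on spiral domains near a critical point are due to Shimomura (see [IKSY]) and Guzzetti [G2]. The latter treats $y$ as a perturbed elliptic function, as is done here.

◇) [**Explicit solutions.**] For $\alpha=\beta=\gamma=0$, $\delta=1/2$, the solutions are Picard's functions $\mathcal P(\nu_1+\nu_2\tau,\tau)$. Brezhnev [Br] described the poles of the Picard and Hitchin solutions on all of $\mathbf H$. For other solutions, poles close to a critical point are located in [G3].

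◇) [**Growth of traces.**] The growth of monodromy traces along the Farey tree was studied by Bowditch [Bw], and for four singular points by Maloni, Palesi and Tan [MPT]. Section 4 adapts their method. For quasi-Fuchsian groups, the function $w$ below is a multiple of the complex length of a lamination (see [KS]). For Markov numbers it is a multiple of Fock's function [F], [SV]. Related geometric results for Fuchsian groups compare grafting rays with Teichmüller rays [CDR], [Gu].

### 1.2 Results of the Paper

**1)** A criterion in terms of monodromy traces decides, for every solution and every irrational $\xi$, whether near $\xi$
$$
y(\tau)=\mathcal P\big(w(\Re\tau)+O(\Im\tau),\ \tau\big),\qquad \Im w>0 ,
$$
with $w$ Lipschitz. The value $w(\xi)$ is given by a rapidly convergent series built from the traces, and conversely $w$ determines all the traces (Theorem 1). This extends Jimbo's formula for the exponent $\sigma$ to the irrational points. No condition is imposed on the coefficients or on the monodromy, and no neighborhoods of poles are removed.

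**2)** Near such a point the poles come in pairs, labelled by two integers and situated at
$$
\tau=\frac{m+w(m/n)}{n}+O(n^{-2}).
$$
There are no other poles near the point (Theorem 2).

**3)** These points are dense for every solution with unbounded braid orbit. For generic coefficients they have full measure for every solution (Theorem 3). Full measure for the remaining coefficients is not proved here.

The paper is organized as follows.

- Section 2: monodromy data and the elliptic form of PVI.
- Section 3: statements.
- Section 4: construction of $w$.
- Sections 5, 6, 7: proofs of Theorems 1, 2, 3.
- Section 8: the quantum cohomology of $\mathbf{CP}^2$.
- Appendix: the estimate for the differential equation.

## 2. Review of the Isomonodromy Deformations

Choose $\theta=(\theta_0,\theta_x,\theta_1,\theta_\infty)$ with $\theta_\infty\ne0$ and
$$\theta_0^2=-2\beta,\quad \theta_x^2=1-2\delta,\quad \theta_1^2=2\gamma,\quad (\theta_\infty-1)^2=2\alpha.$$
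A solution $y$ (never identically $0,1,x,\infty$) defines an isomonodromic family of traceless $2\times2$ Fuchsian systems, with poles $0,x,1,\infty$ and exponents $\pm\theta_i/2$ [JM]. The monodromy traces depend holomorphically on $\theta$ and on the Cauchy data of $y$.

Identify a slope $p/q\in\mathbf Q\cup\{\infty\}$ with the primitive vectors $\pm e$, where $e=(p,q)$. When $\tau\to p/q$ along a geodesic, two of the four poles collide. Define
$$
T(e)=T(p/q):=-\mathrm{Tr}\,(\text{monodromy of the loop enclosing these two poles}).
$$
The loop is the simple closed curve of slope $p/q$. The values of $-T$ are the numbers $\mathrm{Tr}(M_iM_j)$ of [G1], taken over all the branches of $y$.

Two vectors forming a basis of $\mathbf Z^2$ are called *neighbors*. For neighbors $e,e'$, the numbers $X=T(e)$, $X'=T(e')$, $Z=T(e+e')$ satisfy the Fricke relations [CL], [MPT]:
$$
X^2+X'^2+Z^2-XX'Z+A(e)X+A(e')X'+A(e+e')Z+A_0=0, \tag{1}
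$$
$$
T(e+e')+T(e-e')=T(e)T(e')-A(e+e'). \tag{2}
$$
The constants depend only on $\theta$, and $A(e)$ depends only on $e$ modulo 2. Functions $T$ satisfying (1) and (2) correspond to points of a cubic surface, on which the pure braid group acts through $\Gamma(2)$. The orbit is bounded if and only if $T$ is bounded.

### 2.1 The elliptic form

With $y=\mathcal P(u,\tau)$, PVI takes the form of Fuchs, Painlevé and Manin [M]:
$$
(2\pi i)^2\frac{d^2u}{d\tau^2}=\alpha\wp'(u)+\gamma\wp'\big(u-\tfrac12\big)-\beta\wp'\big(u-\tfrac\tau2\big)+\big(\tfrac12-\delta\big)\wp'\big(u-\tfrac{1+\tau}2\big).
$$
Expanding $\wp'$ in trigonometric functions gives
$$
u''=\sum_{k\in\mathbf Z}U_k'\big(u-\tfrac{k\tau}2\big),\qquad U_k(v)=-\frac{\alpha_k}{4\sin^2\pi v}-\frac{\gamma_k}{4\cos^2\pi v}, \tag{3}
$$
where $(\alpha_k,\gamma_k)$ is $(\alpha,\gamma)$ for even $k$ and $(-\beta,\frac12-\delta)$ for odd $k$.

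A *frame at* $e$ is a pair $e=(p,q)$, $e'=(p',q')$ with $pq'-p'q=1$. It defines new variables
$$
\tau=\frac{p\tilde\tau+p'}{q\tilde\tau+q'},\qquad \tilde u=(q\tilde\tau+q')u=\frac{u}{p-q\tau},\qquad \tilde y=\mathcal P(\tilde u,\tilde\tau),\qquad \tilde x=x(\tilde\tau).
$$
This is a symmetry of PVI which permutes $\theta_0,\theta_x,\theta_1$. An affine function $u=\ell(\tau)$ becomes an affine function of $\tilde\tau$, with derivative $q\ell(p/q)$.

The slope $r_n$ of $ne+e'$ corresponds to $\tilde\tau=n$, and
$$
\Im\tau=\frac{\Im\tilde\tau}{|q\tilde\tau+q'|^2},\qquad \Big|\tau-\frac pq\Big|=\frac1{|q||q\tilde\tau+q'|},\qquad |\tau-r_n|=\frac{|\tilde\tau-n|}{|qn+q'||q\tilde\tau+q'|}. \tag{4}
$$
Let $B(e)$ be the horodisc $\Im\tilde\tau\ge1/2$. Every $\tau\in\mathbf H$ satisfies $\Im\tilde\tau\ge\sqrt3/2$ in some frame.

### 2.2 Three known results

**(J)** ([J]; see also [Bo] and [G1, Propositions 2 and 4].) Suppose that no $\theta_i$ is an integer, that $T(e)=-2\cos\pi\sigma$ with $0<\Re\sigma<1$, and that no $\sigma\pm\theta_i\pm\theta_j$ is an even integer. Then, in a frame at $e$,
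$$\tilde y=a\tilde x^{1-\sigma}\big(1+O(|\tilde x|^c)\big),\qquad a\neq0,\ c>0,$$
as $\tilde x\to0$ with bounded argument. All such $\sigma$ occur.

**(P)** ([IIS].) For every $\theta$, PVI is a holomorphic flow on Okamoto's space of initial conditions, and the map from this space to the cubic surface is proper. Hence solutions whose traces on one fixed Farey triangle are bounded form a normal family of meromorphic functions on $\mathbf H$.

**(B)** ([CL, Theorem C and the preceding discussion].) Orbits of length at most 4 exist only when the coefficients of the cubic lie in a proper algebraic subset. Any other bounded orbit requires these coefficients to be real. An infinite bounded orbit comes from an $SU(2)$ representation, for a suitable choice of the local traces.

## 3. Behavior at an Irrational Point

**Definition.** A point $\xi\in\mathbf R$ is a *Picard point* of $y$ if there are an open interval $J\ni\xi$, a Lipschitz function $w:J\to\mathbf H$ and $C,h>0$ with the following property. For every $\tau$ with $\Re\tau\in J$ and $0<\Im\tau<h$,
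$$
y(\tau)=\mathcal P\big(w(\Re\tau)+\varepsilon,\ \tau\big)\quad\text{for some }\ |\varepsilon|\le C\,\Im\tau. \tag{5}
$$

Let $\omega(\tau)$ be the length of a shortest nonzero vector of $\Lambda_\tau$. Since $|q\tau-p|\ge\max(|q|\Im\tau,|q\Re\tau-p|)$,
$$
\Im\tau/\omega(\tau)\to0\quad\text{as }\tau\text{ tends to an irrational point.} \tag{6}
$$
So the error in (5) is negligible compared with the periods. In particular, when $\tau\to\xi$ non-tangentially, $y$ is asymptotic in this sense to the single Picard solution $\mathcal P(w(\xi),\tau)$.

**Theorem 1** [Behavior and connection formulae]. *Let $y$ be any solution of any equation PVI. Let $\xi=[a_0;a_1,a_2,\dots]$ be irrational, with convergents $p_n/q_n$, and put $T_n=T(p_n/q_n)$.*

*(i) If the sequence $T_n$ is unbounded, then $\xi$ is a Picard point, and $w$ can be chosen so that*
$$
T(p/q)=2\cos\big(2\pi q\,w(p/q)\big)\quad\text{for every reduced fraction }p/q\in J. \tag{7}
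$$
*For large $n$ the numbers $\lambda_n=q_nw(p_n/q_n)$ satisfy*
$$
2\cos2\pi\lambda_n=T_n,\qquad\Im\lambda_n>0,\qquad \kappa_n:=\lambda_{n+1}-a_{n+1}\lambda_n-\lambda_{n-1}\to0. \tag{8}
$$
*More precisely $\kappa_n=O(|T_nT_{n-1}|^{-1})$. With $d_n=|q_n\xi-p_n|$ and any large $N$,*
$$
w(\xi)=\lim_{n\to\infty}\frac{\lambda_n}{q_n}=d_N\lambda_{N-1}+d_{N-1}\lambda_N+\sum_{n\ge N}d_n\kappa_n. \tag{9}
$$

*(ii) If the sequence $T_n$ is bounded, then $\xi$ is not a Picard point. The functions $\tilde y$, taken in the frames formed by consecutive convergents, are a normal family.*

**Remark.** Conditions (8) determine $\lambda_n$, for large $n$, up to adding $mp_n+m'q_n$ with fixed integers $m,m'$. This adds $m\xi+m'$ to $w(\xi)$, which does not affect (5). Thus (9) computes the behavior from the monodromy data. Conversely, (7) and (2) recover all the traces from $w$ on any interval. This connects any two Picard points with each other and with the critical points.

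**Theorem 2** [Poles]. *Let $\xi$ be an irrational Picard point. There are an open interval $J'\ni\xi$ and constants $C_1,n_0$ such that the discs*
$$
D_{m,n}:\quad\Big|\tau-\frac{m+w(m/n)}n\Big|\le\frac{C_1}{n^2},\qquad m,n\in\mathbf Z,\quad n\ge n_0,\quad \frac mn\in J',
$$
*are pairwise disjoint. Each contains exactly two poles of $y$, counted with multiplicity. Every pole sufficiently close to $\xi$ lies in one of them.*

**Theorem 3** [The set of Picard points].

*(i) If $T$ is unbounded, the Picard points form an open dense subset of $\mathbf R$. In particular, by Theorem 2, $\mathbf R$ is a natural boundary. If $T$ is bounded, there are no Picard points.*

*(ii) If the cubic surface contains no bounded orbit, then for every solution almost every real number is a Picard point. By (B), this applies to all $\theta$ outside a closed set of measure zero.*

**Plan of the proof.** The differential equation is estimated only once, in the following proposition, which is proved in the Appendix. It is a form of the elliptic representation that is uniform on a horodisc of fixed size. Since these horodiscs overlap, the representations at different rational points can be matched, and this produces $w$.

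**Proposition 1** [Behavior in a horodisc]. *There are $K$ and $C$, depending only on a bound for $\theta$, with the following property. Let $|T(e)|>K$, and work in a frame at $e$, omitting tildes. There is an affine function $\ell(\tau)=\nu_1+\nu_2\tau$, with $2\cos2\pi\nu_2=T(e)$, for which (a) and (b) hold. Here $b=|\Im\nu_2|$, and $\tau_*$ is the real point at which $\ell$ is real.*

*(a) If $\Im\tau\ge1/2$, then $y(\tau)=\mathcal P(\ell(\tau)+\varepsilon,\tau)$ for some $|\varepsilon|\le C/b$.*

*(b) If $\Im\tau\ge3/4$, there is a point $t$ with*
$$\tfrac12\le\Im t\le1,\qquad |t-\tau|\le2\Im\tau,\qquad \mathrm{dist}\big(\ell(t),\tfrac12\Lambda_t\big)\ge\tfrac1{50},$$
*such that $y(t)=\mathcal P(\ell(t)+\varepsilon_t,t)$ and, for a suitable $\varepsilon$ in (a),*
$$
|\varepsilon_t|\le \frac Cb,\qquad|\varepsilon-\varepsilon_t|\le\frac{C\,\Im\tau}{b\,|\tau-\tau_*|}.
$$

Both assertions persist if $\ell$ is replaced by $\pm\ell+m+m'\tau$ with integers $m,m'$. Below, $K$ is enlarged finitely many times, depending only on $\theta$. This makes $b$ as large as needed.

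## 4. The Monodromy Data along the Farey Tree

This section uses only (1) and (2). The *children* of a basis $(e,e')$ are $(e,e+e')$ and $(e+e',e')$. The basis is *escaping* if
$$
|T(e)|>K,\qquad|T(e')|>K,\qquad|T(e+e')|>\tfrac13|T(e)T(e')|.
$$
An interval whose endpoints $p/q$, $p'/q'$ are neighbors, with $q,q'\ge1$, is a *Farey interval*. It is identified with the basis $(p,q),(p',q')$.

**Lemma 1.** *Let $(e,e')$ be escaping. Then its children are escaping, and $|T(e+e')|\ge2\max(|T(e)|,|T(e')|)$. If $\lambda,\lambda'\in\mathbf H$ satisfy $2\cos2\pi\lambda=T(e)$ and $2\cos2\pi\lambda'=T(e')$, there is $\lambda''$ with*
$$
2\cos2\pi\lambda''=T(e+e'),\qquad|\lambda''-\lambda-\lambda'|\le Ce^{-2\pi\Im(\lambda+\lambda')}, \tag{10}
$$
*where $C$ depends only on $\theta$.*

*Proof.* In the notation of (1), $|Z|\ge\frac K3\max(|X|,|X'|)$. By (2), $T(2e+e')=XZ-X'+O(1)$, which exceeds $|XZ|/3$ in modulus. The other child is treated in the same way.

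The numbers $Z_\pm=2\cos2\pi(\lambda\pm\lambda')$ have sum $XX'$ and product $X^2+X'^2-4$. So (1) gives
$$(Z-Z_+)(Z-Z_-)=O(|Z|).$$
Also $|Z_-|\le2\max(|X|,|X'|)+2\le|Z|/2$. Hence $Z=Z_+ +O(1)$, which gives (10). □

**Lemma 2.** *On an escaping Farey interval $I$ there is a Lipschitz function $w:I\to\mathbf H$ satisfying (7). The numbers $\lambda(p,q):=qw(p/q)$ satisfy (10) for $I$ and all its descendants.*

*Proof.* Choose $\lambda$ at the two endpoints, and define it at successive mediants by Lemma 1. Put $b(g)=\Im\lambda(g)$. By (10),
$$b(g+g')-1\ge(b(g)-1)+(b(g')-1).$$
Hence $b(p,q)\ge cq$ for some $c>0$ depending on $I$.

Put $w(p/q)=\lambda(p,q)/q$. When a Farey interval is divided at its mediant, of denominator $N$, the difference quotient of $w$ on either half differs from that on the whole by at most $CNe^{-2\pi cN}$. Along a chain of subdivisions $N$ strictly increases. So the difference quotients on all descendants are uniformly bounded.

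Each generation partitions $I$, and every rational of $I$ eventually appears as an endpoint. Thus $w$ is Lipschitz on the rationals. It extends to $I$ with $\Im w\ge c$. □

**Lemma 3.** *For each Farey interval $I_0$ there is $j_0$ such that every descendant of generation $j\ge j_0$ either is escaping or has an endpoint with $|T|\le K$.*

*Proof.* Suppose that a descendant $(g,g')$ is not escaping and that both its traces exceed $K$ in modulus. By (2), $(g,-g')$ is escaping. Up to signs, the ancestors of $(g,g')$ are descendants of $(g,-g')$. By Lemma 1, an endpoint of $I_0$ then has $|T|\ge2^jK$. This bounds $j$. □

Relation (1) is a monic quadratic in each variable. So there is $K'$ such that
$$
\text{if two traces of a Farey triangle have modulus}\le K,\text{ the third has modulus}\le K'. \tag{11}
$$

## 5. Proof of Theorem 1. The Connection Problem

### 5.1 Comparison of two Picard solutions

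Let $\Delta$ be the disc $|\tau-e^{i\pi/3}|\le1/10$. It lies in the horodiscs at $\infty$, $0$ and $1$. Recall that $\mathcal P(u,\tau)=\mathcal P(v,\tau)$ if and only if $u\equiv\pm v$ modulo $\Lambda_\tau$.

**Lemma 4.** *(i) Let $\ell,\hat\ell$ be affine and $0<\eta\le1/10$. Suppose that for each $\tau\in\Delta$ one of $\ell(\tau)\pm\hat\ell(\tau)$ is within $\eta$ of $\Lambda_\tau$. Then, for one choice of sign, both coefficients of $\ell\pm\hat\ell$ are within $45\eta$ of integers.*

*(ii) Let $y_n=\mathcal P(\ell_n+\varepsilon_n,\tau)$ on $\Delta$, with $\ell_n$ affine and $|\varepsilon_n|\le1/50$. If $y_n$ converges uniformly in the spherical metric, the coefficients of $\ell_n$ have bounded imaginary parts.*

*Proof.* (i) One of the signs occurs on at least half the area of $\Delta$. For this sign, consider the functions $g=\ell\pm\hat\ell-m-m'\tau$, with integers $m,m'$, such that $|g|\le\eta$ somewhere on $\Delta$.

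Suppose all of them had $|g'|>40\eta$. The discs $\{|g|\le3\eta\}$ would lie in the disc concentric with $\Delta$ of twice the radius. There $\omega(\tau)>6\eta$, so these discs would be disjoint. The discs $\{|g|\le\eta\}$ would then have total area at most $4/9$ of that of $\Delta$, a contradiction. So some $g$ has $|g'|\le40\eta$, and therefore $|g(0)|\le45\eta$.

(ii) The map $\mathcal P(\cdot,\tau)$ is a homeomorphism of $\mathbf C/(\pm1,\Lambda_\tau)$ onto the sphere, and depends continuously on $\tau$ in the compact set $\Delta$. So (i) applies to $\ell_n$ and $\ell_m$, with $\eta=1/10$, for all large $n,m$. □

### 5.2 The behavior over an escaping interval

**Proposition 2.** *Every interior point of an escaping Farey interval $I$ is a Picard point, with the function $w$ of Lemma 2.*

*Proof.* For neighbors $e,f$ with slopes in $I$, let $\ell_{e,f}$ be the affine function agreeing with $w$ at these two slopes. Its derivative is bounded by the Lipschitz constant of $w$. Put $\lambda(-g)=-\lambda(g)$. In Steps 1 and 2 all constants depend only on $\theta$.

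**Step 1: identification of $\ell$.** Let $e=(p,q)$, $q>0$, have slope in the interior of $I$, and put $b=b(e)$. It is the sum of its two Farey parents. Let $e'=(p',q')$ be the parent for which $(e,e')$ is a frame.

Up to sign, the neighbors of $e$ are the vectors $f_n=ne+e'$. The basis $(e,f_n)$ for $n\ge0$, and the basis $(e,-f_n)$ for $n<0$, are descendants of $I$. The parents of $e$ are $f_0$ and $-f_{-1}$. The errors in (10) for these bases decrease geometrically with $|n|$. Summing them gives, uniformly in $n\in\mathbf Z$,
$$
\lambda(f_n)=n\lambda(e)+\lambda(e')+O(e^{-2\pi b}). \tag{12}
$$
In the frame $(e,e')$, the function $\ell_{e,f_n}$ becomes
$$\ell_n(\tilde\tau)=\lambda(e)(\tilde\tau-n)+\lambda(f_n).$$

Let $\ell$ be given by Proposition 1 at $e$, normalized so that $\nu_2=\lambda(e)$. Apply Proposition 1 also at $f_1$ and $f_2$, where $b(f_n)\ge b$. The three horodiscs contain $\Delta+1$. So Lemma 4(i) gives
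$$
\ell(n)\equiv\pm\lambda(f_n)+O(1/b)\pmod{\mathbf Z},\qquad n=1,2.
$$
Now $\Im\ell(2)-\Im\ell(1)=b$, while $b(f_2)=b(f_1)+b+O(1)$ and $b(f_1)\ge b$. This forces both signs to be $+$.

After adding an integer to $\ell$, (12) shows that for every $n$
$$
\ell-\ell_n\ \text{ is a constant of size }O(1/b). \tag{13}
$$
In the original variables, Proposition 1(a) therefore gives, for every neighbor $f$ of $e$,
$$
y(\tau)=\mathcal P\Big(\ell_{e,f}(\tau)+O\Big(\frac{|q\tau-p|}{b(e)}\Big),\tau\Big),\qquad\tau\in B(e). \tag{14}
$$
Moreover $\tau_*=-b(e')/b+O(b^{-2})$, with $0<b(e')\le b$ and $0<q'<q$. Hence
$$
|\tau_*|\le2,\qquad|\tau_*+q'/q|\le2. \tag{15}
$$

**Step 2: improvement of the error.** Let $Y=\Im\tilde\tau\ge\sqrt3/2$ and $R=|\tilde\tau-\tau_*|$. The claim is that for a suitable $n$
$$
\tilde y(\tilde\tau)=\mathcal P\Big(\ell_n(\tilde\tau)+O\Big(\frac Y{bR}\Big),\tilde\tau\Big). \tag{16}
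$$
If $R\le10Y$, this follows from Step 1 with $n=0$.

Let $R>10Y$. Take $t$ from Proposition 1(b), and let $n$ be an integer nearest to $\Re t$. Then $t$ lies in the horodisc at $f_n$, and
$$
|\tilde\tau-n|\le4Y,\qquad|n-\tau_*|\ge R/2>4. \tag{17}
$$
Thus $n\ne0,-1$, so the slope of $f_n$ is interior to $I$. By (13), $|\Im\lambda(f_n)|\ge bR/3$.

Apply (14) at $f_n$, with neighbor $e$, and write the result in the frame at $e$:
$$
\tilde y(t)=\mathcal P(\ell_n(t)+\varepsilon',t),\qquad\varepsilon'=O\big(1/(bR)\big).
$$
The numbers $\ell_n(t)+\varepsilon'$ and $\ell(t)+\varepsilon_t$ have the same image under $\mathcal P$. Both are within $O(1/b)$ of $\ell(t)$, whose distance from $\frac12\Lambda_t$ is at least $1/50$. For large $b$ they must be equal. Since $\ell-\ell_n$ is constant,
$$
\ell(\tilde\tau)+\varepsilon=\ell_n(\tilde\tau)+\varepsilon'+(\varepsilon-\varepsilon_t).
$$
Proposition 1(b) now gives (16).

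**Step 3: return to $\tau$.** Let $\Re\tau$ lie in a compact subset of the interior of $I$, and let $\Im\tau$ be small. Choose $e=(p,q)$ with $\Im\tilde\tau\ge\sqrt3/2$. Then one may take $q\ge1$, and $|\tau-p/q|\le(2\Im\tau)^{1/2}$. So $p/q$ is interior to $I$.

By (15), $|q\tilde\tau+q'|\le4qR$. By (4), the error in (16) becomes, in the original variables, at most
$$
\frac{CY}{bR\,|q\tilde\tau+q'|}\le\frac{4Cq}{b}\,\Im\tau=\frac{4C\,\Im\tau}{\Im w(p/q)}=O(\Im\tau).
$$

It remains to show that $\ell_{e,f_n}(\tau)=w(\Re\tau)+O(\Im\tau)$. Both functions are Lipschitz, and they agree at $p/q$ and at $r_n$. So it suffices that $\tau$ be within $O(\Im\tau)$ of one of these two points.

If $R\le10Y$, then (4) gives $|\tau-p/q|\le40\,\Im\tau$. If $R>10Y$, then (15) and (17) give $|qn+q'|\ge qR/4$, and (4) gives $|\tau-r_n|\le64\,\Im\tau$. □

### 5.3 End of the proof

Put $c_n=(p_n,q_n)$.

(i) The descendants of $[a_0,a_0+1]$ that contain $\xi$ include $(c_{n-1},c_n)$ and $(c_{n-1}+c_n,c_n)$ for $n\ge2$. Suppose that none of them is escaping. If $n$ is large and $|T_n|>K$, Lemma 3 gives
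$$|T(c_{n-1})|\le K,\qquad|T(c_{n-1}+c_n)|\le K.$$
Then $|T_n|\le K'$ by (11). So $T_n$ is bounded, contrary to the hypothesis.

Thus $\xi$ lies in an escaping interval. Proposition 2 and Lemma 2 give (5) and (7). Summing (10) over the bases $(c_n,c_{n-1}+jc_n)$, $0\le j<a_{n+1}$, gives the bound on $\kappa_n$.

The number $S_n=d_n\lambda_{n-1}+d_{n-1}\lambda_n$ is a convex combination of the values of $w$ at two consecutive convergents, so $S_n\to w(\xi)$. Since $d_{n-1}=a_{n+1}d_n+d_{n+1}$, one has $S_{n+1}-S_n=d_n\kappa_n$. This proves (9).

(ii) By (1), $T(c_{n-1}+c_n)$ is also bounded. Order $c_{n-1},c_n$ to form a frame. The frames fall into finitely many classes modulo $\Gamma(2)$, so (P) shows that the functions $\tilde y$ are a normal family.

For $\tilde\tau\in\Delta$, (4) gives $|\tau-\xi|=O(q_n^{-2})$. If $\xi$ were a Picard point, then on $\Delta$
$$\tilde y=\mathcal P\big((q\tilde\tau+q')w(\xi)+O(1/q_n),\ \tilde\tau\big).$$
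Along a convergent subsequence, Lemma 4(ii) would bound $q_n\Im w(\xi)$. This is impossible because $\Im w(\xi)>0$. □

## 6. Proof of Theorem 2. Position of the Poles

Shrink $J$ so that $w$ is bounded and $\Im w$ is bounded below by a positive constant. Let $\tau_{m,n}$ be the center of $D_{m,n}$.

If $\tau$ is a pole close to $\xi$, then (5) gives $w(\Re\tau)+O(\Im\tau)=n\tau-m$ for some integers $m,n$. Taking imaginary parts shows that $n$ is positive and comparable to $1/\Im\tau$. Hence $\tau=m/n+O(1/n)$. The Lipschitz property then gives $\tau=\tau_{m,n}+O(n^{-2})$. So $\tau\in D_{m,n}$ if $C_1$ is large.

Conversely, on $D_{m,n}$ formula (5) reads $y=\mathcal P(v,\tau)$, with
$$
|v+n(\tau-\tau_{m,n})|\le C_2/n.
$$
The constant $C_2$ does not depend on $C_1$ once $n_0$ is large. Take $C_1\ge3C_2$. By (6), one can choose $J'$ and $n_0$ so that $2C_1/n<\omega(\tau)/2$ on all the discs. In particular $|v|<\omega(\tau)/2$.

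The map $z\mapsto\mathcal P(\sqrt z,\tau)$ is injective for $|z|<\omega(\tau)^2/4$, with a simple pole at $0$. Thus $z=v^2$ is a holomorphic function of $\tau$ on $D_{m,n}$. Its zeros are the poles of $y$, with the same multiplicities. On the boundary circle,
$$
|z-n^2(\tau-\tau_{m,n})^2|\le\tfrac79\,n^2|\tau-\tau_{m,n}|^2.
$$
By Rouché's theorem there are exactly two zeros.

Finally, $v=w(\Re\tau)+\varepsilon-(n\tau-m)$. If $\tau$ belonged to two discs, the two values of $v$ would differ by a nonzero period shorter than $\omega(\tau)$. So the discs are disjoint. □

## 7. Proof of Theorem 3. The Set of Picard Points

**Lemma 5.** *If a function $T$ satisfying (1) and (2) is unbounded, every Farey interval $I_0$ has an escaping descendant.*

*Proof.* Suppose that $I_0$ has none. By Lemma 3, in every sufficiently deep Farey triangle over $I_0$, each side has an endpoint with $|T|\le K$. So two of its vertices have $|T|\le K$. By (11), $|T|$ is bounded on $I_0$, say by $M$.

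Take a frame $(e,e')$ with the slope of $e$ interior to $I_0$, and put $f_n=ne+e'$. By (2), the pairs $(T(f_{2n}),T(f_{2n+1}))$, $n\in\mathbf Z$, form an orbit of an invertible affine map of $\mathbf C^2$. The orbit is bounded in both directions, because the slopes of $f_n$ tend to that of $e$. By the Jordan form it is almost periodic. So it returns arbitrarily close to its initial point along a sequence $n_k\to\infty$.

Let $D\in\Gamma(2)$ fix $e$ and send $e'$ to $f_2$. For any primitive vector $g$, relation (2) expresses $T(D^ng)$ as a polynomial in $T(e),T(f_{2n}),T(f_{2n+1})$ which does not depend on $n$. Hence $T(g)=\lim T(D^{n_k}g)$. For large $k$ the slope of $D^{n_k}g$ is in $I_0$. Therefore $|T(g)|\le M$ for all $g$, a contradiction. □

(i) The set of Picard points is open by definition. If $T$ is unbounded, it is dense by Lemma 5 and Proposition 2. If $T$ is bounded, it contains no irrational by Theorem 1(ii), so it is empty.

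(ii) Let $\Sigma$ be the closed set of points that are not Picard points, and let $\xi\in\Sigma$ be irrational. Let $G_n$ be the matrix with columns $c_n$ and $c_n+c_{n-1}$. The corresponding Farey interval contains $\xi$ and has length at most $q_n^{-2}$.

By Theorem 1 and (1), the functions $T\circ G_n$ are bounded on a fixed Farey triangle. Pass to a subsequence on which $G_n$ is constant modulo 2 and $T\circ G_n$ converges pointwise. The limit is a point of the same cubic surface, up to a permutation of the coordinates. By hypothesis it is unbounded.

By Lemma 5, the limit has an escaping basis $(g,g')$ with positive entries. The escaping condition is open, so $(G_ng,G_ng')$ is escaping for $T$ when $n$ is large in the subsequence. This gives an open interval disjoint from $\Sigma$, of length at least $cq_n^{-2}$, within distance $q_n^{-2}$ of $\xi$.

So no irrational point of $\Sigma$ is a density point. By Lebesgue's theorem $\Sigma$ has measure zero. □

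## 8. PVI Associated to the Quantum Cohomology of $\mathbf{CP}^2$

This transcendent has $\theta=(0,0,0,-2)$, and its three traces $\mathrm{Tr}(M_iM_j)$ equal $-7$ [G3]. It belongs to the class $\mathrm{Tr}(M_iM_j)<-2$ studied in [G1]. After a modular change of $\tau$, one has $T(0)=T(1)=T(\infty)=7$, and $A(e)=8$ for all $e$.

Let $M$ denote the Markov numbers, indexed by
$$M(0)=M(1)=M(\infty)=1,\qquad M(e+e')+M(e-e')=3M(e)M(e').$$
By the Markov equation, $9M^2-2$ satisfies (2). So $T=9M^2-2$. Only finitely many slopes have $M$ below a given bound. Hence *every* irrational is a Picard point.

In Lemma 2 all the numbers $\lambda$ can be taken purely imaginary. Then
$$
w=\frac i\pi\,\psi,\qquad \psi(p/q)=\frac1q\,\mathrm{arccosh}\,\frac{3M(p/q)}2 ,
$$
and $\psi$ is Fock's function [F], [SV]. Near every irrational point,
$$
y(\tau)=\mathcal P\Big(\frac i\pi\,\psi(\Re\tau)+O(\Im\tau),\ \tau\Big).
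$$
Write $(m,n)=k(p,q)$ with $p,q$ coprime and $k\ge1$. By Theorem 2, the poles near that point come in pairs, situated at
$$
\tau=\frac pq+\frac{i}{\pi kq^2}\,\mathrm{arccosh}\,\frac{3M(p/q)}2+O\Big(\frac1{k^2q^2}\Big).
$$

## Appendix: Derivation of the Behavior in a Horodisc

Proposition 1 is proved here. Tildes are omitted, $Y=\Im\tau$, and $b$ is large. The constants $C$ depend only on a bound for $\theta$.

Until A.5, assume that no $\theta_i$ is an integer and that $T(e)\notin\mathbf R$. Then (J) applies, since $|\Im\sigma|$ is large. Put $\nu_2=(1-\sigma)/2$, so that $2\cos2\pi\nu_2=T(e)$ and $0<\Re\nu_2<1/2$.

As $Y\to\infty$, one has $x\sim16e^{\pi i\tau}$. One also has $\mathcal P(u,\tau)\sim-4e^{2\pi iu}$ when $\Im u/Y$ stays in a compact subset of $(0,\frac12)$. The relative errors are exponentially small. So (J) gives an affine function $\ell=\nu_1+\nu_2\tau$ and a solution $u$ of (3), with $y=\mathcal P(u,\tau)$, such that $u-\ell$ and $u'-\nu_2$ decay exponentially in vertical strips.

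### A.1 Notation

Put
$$
\mu_k=\nu_2-\frac k2,\qquad s=\frac{\Im\ell(\tau)}Y,\qquad S=|\nu_2-s|=\frac{b|\tau-\tau_*|}Y\ge b,
$$
$$
h_k=\Big|\Im\Big(\ell(\tau)-\frac{k\tau}2\Big)\Big|=Y\Big|s-\frac k2\Big|=\big|\Im\big(\mu_k(\tau-\tau_*)\big)\big|.
$$
For $Y\ge1/3$ one has $\big|S-|\mu_k|\big|\le3h_k$, and
$$
\frac1{|\mu_k|}\le\frac{1+3h_k}S,\qquad\sum_ke^{-h_k}\le C,\qquad h_j+h_k\ge\frac Y2\quad(j\ne k). \tag{18}
$$

Let $\rho=1/50$. The *holes* are the discs
$$H_{jk}=\{\tau:\ |\ell(\tau)-j/2-k\tau/2|<\rho\},\qquad j,k\in\mathbf Z,$$
of radius $\rho/|\mu_k|$. Their closures are disjoint in the region $Y\ge1/3$, because there the points of $\frac12\Lambda_\tau$ are at least $1/6$ apart.

Let $L$ be the ray $s=1/4$, which starts at $\tau_*$. On $L$ one has $Y\ge0.9|\tau-\tau_*|$ and $h_k\ge Y/4$. In the sector between $L$ and the vertical through $\tau_*$, the function $s$ stays in a compact subset of $(0,\frac12)$. There the right side of (3) is exponentially small while $u-\ell$ is bounded. Integration along horizontal segments shows that $u-\ell$ and $u'-\nu_2$ also tend to zero along $L$.

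### A.2 An almost conserved velocity

Continue $u$ along a path in $Y\ge1/3$ that avoids the holes, as long as
$$
|u-\ell|\le\rho/2,\qquad|u'-\nu_2|\le1. \tag{19}
$$
Write $U_k$ for $U_k(u-k\tau/2)$. Then $|U_k|+|U_k'|\le Ce^{-2\pi h_k}$. Define
$$
P_k=u'-\frac k2,\qquad R_k=\Big(1-\frac{2U_k}{P_k^2}\Big)^{1/2},\qquad Q=u'+\sum_kP_k(R_k-1),
$$
taking the root close to 1. Here $|P_k|\ge|\mu_k|/2$.

Differentiating $(P_kR_k)^2=P_k^2-2U_k$ gives $(P_kR_k)'=(u''-U_k')/R_k$. By (3),
$$
Q'=\sum_k\sum_{j\ne k}(R_k^{-1}-1)\,U_j'.
$$
Only products of two *different* terms of the potential remain. So (18) gives
$$
|Q'|\le\frac{Ce^{-2Y}}{S^2}\le\frac{Ce^{-Y}}{b^2|\tau-\tau_*|^2},\qquad |u'-Q|\le CW,\quad W:=\sum_k\frac{e^{-2\pi h_k}}{|\mu_k|}\le\frac CS. \tag{20}
$$

### A.3 The estimate outside the holes

Fix $R\ge1/2$. Come down from infinity along $L$ to the circle $|\tau-\tau_*|=R$. This part of $L$ meets no hole. On it $W\le Ce^{-Y}/b$, and $Q\to\nu_2$ at infinity. So (20) gives $|u-\ell|+|u'-\nu_2|\le C/b$ there.

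Then follow the circle in both directions down to height $2/5$. Replace each arc inside a hole by the shorter boundary arc of that hole. If an end lies in a hole, stop on reaching that hole. Call the resulting path $\Gamma_R$.

A detour is at most $\pi/2$ times as long as the arc it replaces. In the closure of $H_{jk}$, both $S$ and $1/W$ are comparable to $|\mu_k|$, and $Y$ varies by at most $2\rho$. So the detours affect the following estimates only by bounded factors.

For $c>0$ and any $\varphi_0$,
$$
\int_0^\pi e^{-cR|\sin(\varphi-\varphi_0)|}\,R\,d\varphi\le\frac\pi c. \tag{21}
$$
The path from infinity to a point of $\Gamma_R$ of height $Y$ stays above height $0.9Y-1$. Hence (20) and (21) give
$$
|Q-\nu_2|\le\frac{Ce^{-Y/3}}{(bR)^2}\ \text{ on }\Gamma_R,\qquad\int_{\Gamma_R}|Q-\nu_2|\,|d\tau|\le\frac C{(bR)^2}. \tag{22}
$$

On the circle $\tau=\tau_*+Re^{i\varphi}$ one has $h_k=R|\mu_k||\sin(\varphi+\arg\mu_k)|$. So $\int e^{-h_k}|d\tau|\le\pi/|\mu_k|$ by (21).

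Consider a subarc on which $S\ge S_0\ge b$, and put $N_k=\max(S_0,|\mu_k|)$. By (18), $1/|\mu_k|\le(1+3h_k)/N_k$ there, and so
$$
\frac{e^{-2\pi h_k}}{|\mu_k|}\le\frac{C|\mu_k|}{N_k^2}\,e^{-h_k}.
$$
It follows that
$$\int W|d\tau|\le C\sum_kN_k^{-2}\le C/S_0.$$
Since $S\le CbR$ on $\Gamma_R$, this and (22) show:
$$
\text{on a subarc of }\Gamma_R\text{ where }S\ge S_0,\text{ the variation of }u-\ell\text{ is at most }C/S_0. \tag{23}
$$
With $S_0=b$ one obtains
$$
|u-\ell|+|u'-\nu_2|\le C/b. \tag{24}
$$
For large $b$ this is strictly stronger than (19). By continuity, $u$ continues along all of $\Gamma_R$, and (23) and (24) hold there.

### A.4 The estimate inside a hole

Suppose that $H_{jk}$ contains a point of the circle with $Y\ge1/2$. Let $\tau_0$ be a point of its detour. Put $v=u-j/2-k\tau/2$, $v_0=v(\tau_0)$ and $v_1=v'(\tau_0)$. By (24), $|v_0|\le2\rho$ and $v_1=\mu_k+O(1/b)$.

Equation (3) reads $v''=V_v$, where
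$$
V(v,\tau)=\sum_{i\in\mathbf Z}U_{k+i}\big(v+\tfrac j2-\tfrac{i\tau}2\big)=\frac a{v^2}+G(v^2,\tau).
$$
Indeed $V$ is even in $v$, and $a$ is constant. The function $G(z,\tau)$ and its first derivatives are holomorphic and bounded by $C$ for $|z|\le1/64$, $Y\ge2/5$.

Put $z=v^2$ and $E=\frac12v'^2-V$. The singular terms cancel, leaving the regular system
$$
z''=4E+4G+4zG_z,\qquad E'=-G_\tau. \tag{25}
$$
Since $E(\tau_0)=v_1^2/2+O(1)$, one has $z''=2v_1^2+O(1)$ in the hole, as long as $|z|\le1/64$. Integrating twice,
$$
z=\big(v_0+v_1(\tau-\tau_0)\big)^2+O(|\mu_k|^{-2}).
$$
The expression in parentheses has modulus at most $5\rho=1/10$. So $|z|<1/64$ persists throughout the hole.

One of the square roots of $z$ is $v_0+v_1(\tau-\tau_0)+O(1/|\mu_k|)$. Also $y=\mathcal P(j/2+k\tau/2+\sqrt z,\tau)$ for either root. Therefore, in the hole,
$$
y(\tau)=\mathcal P(\ell(\tau)+\varepsilon,\tau),\qquad\varepsilon=(u-\ell)(\tau_0)+O(1/S). \tag{26}
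$$

Assertion (a) now follows from (24) and (26), with $R=|\tau-\tau_*|$.

For (b), descend along the circle from $\tau$ to height $2/3$. Let $t$ be the point reached or, if that point lies in a hole, a point of the corresponding detour. Then $t$ has the required position. Put $\varepsilon_t=(u-\ell)(t)$. On the part of $\Gamma_R$ between $t$ and $\tau$ (or $\tau_0$) one has $S\ge S(\tau)/2$. So (23) and (26) give $|\varepsilon-\varepsilon_t|\le C/S(\tau)$, which is (b).

### A.5 Arbitrary coefficients and monodromy data

The trace $T(e)$ is a holomorphic function of $\theta$ and of the Cauchy data, and it is not constant by (J). So any $(\theta,y)$ with $|T(e)|>K$ is a limit of pairs $(\theta^{(n)},y_n)$ of the kind just treated.

The functions $y_n$ converge to $y$ locally uniformly in the spherical metric. This is continuous dependence on the data, using the regular system (25) near the points where $y=0,1,x,\infty$.

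Let $\ell_n$ be the affine function attached to $y_n$. By Lemma 4(ii), the imaginary parts of its coefficients are bounded. The real parts can be reduced modulo 1. So a subsequence of $\ell_n$ converges to an affine function $\ell$ with $2\cos2\pi\nu_2=T(e)$.

For fixed $\tau$, the quantities $\varepsilon,t,\varepsilon_t$ range in compact sets. Conditions (a) and (b) are closed, and their constants are uniform. They pass to the limit, which proves Proposition 1. □
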